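\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[a4paper,hmargin={2.5cm,2.5cm},centering]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb E}\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
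\newcommand{\cX}{\mathcal X}\newcommand{\tH}{\widetilde{\mathcal H}}
\newcommand{\fn}{\mathfrak n}\newcommand{\fb}{\mathfrak b}\newcommand{\fa}{\mathfrak a}
\newcommand{\bp}{\mathbf p}\newcommand{\bx}{\mathbf x}\newcommand{\bn}{\mathbf n}

\title[Degree-free seminorms for polynomial averages]{Degree-free seminorms for multiple averages along polynomials and applications to complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37A30; Secondary: 37A05, 11B30}
\keywords{Multiple averages, Host--Kra seminorms, complexity of polynomial families, nilsystems}

\begin{document}

\begin{abstract}
We prove that in every $\Z^d$-system, a multiple average along $k$ polynomials is controlled by a Host--Kra seminorm built from the leading coefficients of the polynomials and of their differences, each repeated at most $k^3$ times. The bound does not depend on the degrees, the number of variables, or $d$. When these directions act ergodically we obtain the optimal result: the $(k-1)$-step nilfactor is characteristic. In particular, any $k\geq2$ integer polynomials have Host--Kra complexity at most $k-1$, as had been conjectured. We also give an algebraic description of all the controlling seminorms, which is exact for $d=1$ and in general loses a factor $\min\{d,k\}$ in the multiplicities. We use it to disprove the conjecture that Host--Kra complexity equals Weyl complexity.
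\end{abstract}

\maketitle

\section{Introduction}

\subsection{Characteristic factors for polynomial averages}
Let $\bp=(p_0,\dots,p_k)$ be a family of polynomials $\Z^L\to\Z^d$. We always assume that it is \emph{non-degenerate}, meaning that no $p_i-p_j$ with $i\neq j$ is constant. For a $\Z^d$-system $(X,\mu,(T_g)_{g\in\Z^d})$ and $f_0,\dots,f_k\in L^\infty(\mu)$, put
\[
\Lambda(f_0,\dots,f_k)\coloneqq\E_{n\in\Z^L}\int_X T_{p_0(n)}f_0\cdot\ldots\cdot T_{p_k(n)}f_k\,d\mu,
\]
where $\E$ is the limit of the averages along any F\o lner sequence. By Walsh's theorem \cite{W}, the multiple average
\begin{equation}\label{avg}
\E_{n\in\Z^L}T_{p_1(n)}f_1\cdot\ldots\cdot T_{p_k(n)}f_k
\end{equation}
exists in $L^2(\mu)$. When $p_0=0$, it vanishes exactly when $\Lambda$ vanishes for all $f_0$.

A list $\cL$ of subgroups of $\Z^d$ defines a Host--Kra (or box) seminorm $\|\cdot\|_{\cL}$ and a factor $Z_\cL$; see Section~\ref{s:back}. We say that $\cL$ \emph{controls} $\bp$ if, in every $\Z^d$-system,
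\[
\Lambda(f_0,\dots,f_k)=0\quad\text{whenever }\|f_i\|_\cL=0\text{ for some }0\leq i\leq k.
\]

For $b\in\Q^d$ let $G(b)=\Q b\cap\Z^d$. For $i\neq j$ we consider three groups
\[
G(c_{i,j})\subseteq G_{i,j}\subseteq H_{i,j}.
\]
Here $c_{i,j}$ is the leading coefficient of $p_i-p_j$, in the lexicographic order if $L>1$. The group $G_{i,j}$ consists of the integer points in the span of the coefficients of $p_i-p_j$ of top total degree, and $H_{i,j}$ is defined in the same way from all its non-constant coefficients. By ``lexicographic'' we always mean that monomials are compared first by total degree.

Donoso, Koutsogiannis and Sun \cite[Theorem~5.1]{DKS} showed that \eqref{avg} is controlled by the groups $G(b)$, each repeated infinitely often, where $b$ runs over the nonzero non-constant coefficients of the $p_i-p_j$. Together with Ferr\'e Moragues \cite[Theorem~2.5]{DFKS}, they later showed that for $f_i$ finitely many copies of the groups $G_{i,j}$, $j\neq i$, suffice. This was made quantitative in \cite{DKKST1,KKL}. Recently Koutsogiannis, Kuca and Sun \cite[Theorem~1.18]{KKS} proved that $\{H_{i,j}^{\times s}\}_{i<j}$ controls $\bp$ for some finite $s$, and deduced the joint ergodicity conjecture of \cite{DKS}.

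In these results the number of repetitions comes from PET induction and depends on the degrees of the polynomials. The optimal number can be unexpected even for short averages. For $T_1^nf_1\cdot T_2^{n^2}f_2\cdot T_3^{n^2+n}f_3$, Liu \cite{Liu} found that five copies of $T_1$ are necessary and sufficient for $f_1$. Our first theorem removes the dependence on the degrees, with no assumption on the system.

\begin{theorem}[Degree-free seminorm control]\label{T:free}
Let $k\geq2$, $m=\binom{k+1}2$ and $\kappa=\min\{d,k\}$. Every non-degenerate family $p_0,\dots,p_k\colon\Z^L\to\Z^d$ is controlled by each of the lists
\[
\text{\rm(i)}\quad\{G(c_{i,j})^{\times\kappa m}\}_{0\leq i<j\leq k},
\qquad\qquad
\text{\rm(ii)}\quad\{H_{i,j}^{\times\kappa m^{2d}}\}_{0\leq i<j\leq k}.
\]
\end{theorem}

Since $\kappa m\leq k^3$, part (i) replaces the infinite multiplicities of \cite[Theorem~5.1]{DKS} by $k^3$. Part (ii) is a degree-free form of \cite[Theorem~1.18]{KKS}, and its multiplicity has to depend on $d$ (Example~\ref{ex:det}). Like those two results, and unlike \cite{DFKS}, Theorem~\ref{T:free} uses all the pairs $i<j$ for each function.

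\subsection{The optimal step and the complexity of a polynomial family}
The second half of \cite[Theorem~5.1]{DKS} states that if all the groups $G(b)$ above act ergodically, then the infinite-step nilfactor is characteristic. We find the best possible step, under a weaker hypothesis. We write $\cI(H)$ for the $\sigma$-algebra of $H$-invariant sets.

\begin{theorem}[The optimal step]\label{T:sharp}
Let $k\geq2$ and let $p_0,\dots,p_k\colon\Z^L\to\Z^d$ be non-degenerate. Consider a $\Z^d$-system in which $\cI(G(c_{i,j}))=\cI(\Z^d)$ for all $i<j$, for instance one in which every $G(c_{i,j})$ acts ergodically. Then
\[
\Lambda(f_0,\dots,f_k)=0\quad\text{whenever }\|f_i\|_{(\Z^d)^{\times k}}=0\text{ for some }i.
\]
\end{theorem}

The number $k$ cannot be lowered even for $0,n,\dots,kn$ (see \cite{HK}). For $d=1$ the hypothesis always holds, so we obtain the following.

\begin{corollary}\label{C:one}
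Let $k\geq2$ and let $p_1,\dots,p_k\colon\Z^L\to\Z$ be non-constant polynomials with non-constant differences. In every $\Z$-system, the Host--Kra factor of step $k-1$ is characteristic for \eqref{avg}.
\end{corollary}

The least characteristic step is the \emph{Host--Kra complexity} of the family. Its analogue for unipotent affine maps of tori is the \emph{Weyl complexity}. Two conjectures about them go back to work of Bergelson, Leibman and Lesigne \cite{BLL}, Leibman \cite{L10} and Frantzikinakis \cite{F08,F16}: that the two complexities are equal, and that they are at most $k-1$. Both are part of \cite[Conjecture~1.9]{K}. They were known for $k\leq3$ \cite{F08} and for homogeneous families \cite{K}. Corollary~\ref{C:one} proves the second conjecture. The first turns out to be false, and the following notion explains why.

\begin{definition*}
A \emph{relation of order $r$} of $\bp$ is a tuple $(Q_0,\dots,Q_k)$ of real polynomials on $(\R^d)^r$ such that
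\begin{equation}\label{rel}
\sum_{i=0}^kQ_i\big(x_1+p_i(n_1),\dots,x_r+p_i(n_r)\big)=0\qquad\text{for all }x_l\in\R^d,\ n_l\in\Z^L.
\end{equation}
A finite list $\cL=(E_1,\dots,E_s)$ \emph{annihilates} $\bp$ if $\partial_{v_1}\cdots\partial_{v_s}Q_i=0$ for every $r\geq1$, every relation of order $r$, every $i$, and all directions $v_a\in(E_a)^r$.
\end{definition*}

\begin{example}\label{ex:quad}
The family $(0,n,2n,n^2)$ has the relation of order one
\[
(x^2+2x)-2(x+n)^2+(x+2n)^2-2(x+n^2)=0
\]
(see \cite{K}). Hence $(\Z,\Z)$ does not annihilate it.
\end{example}

\begin{theorem}[An algebraic criterion]\label{T:crit}
Let $p_0,\dots,p_k\colon\Z^L\to\Z^d$ be non-degenerate, $k\geq1$, and let $\cL$ be a finite list with at least two entries.
\begin{enumerate}[\rm(i)]
\item If $\cL$ controls $\bp$, then $\cL$ annihilates $\bp$.
\item If $\cL$ annihilates $\bp$, then $\cL^{\times\min\{d,k\}}$ controls $\bp$.
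\end{enumerate}
\end{theorem}

For $d=1$ the criterion is exact: the factor of step $s\geq1$ is characteristic if and only if all relations, of all orders, have degree at most $s$. Kuca \cite{K} proved that the Weyl complexity is the largest degree of a relation of order one. Relations of higher order can have larger degree.

\begin{theorem}\label{T:counter}
There are $38$ distinct nonzero polynomials in $\Z[n]$, with zero constant terms, whose Weyl complexity is at most $5$ and whose Host--Kra complexity is at least $6$.
\end{theorem}

We do not claim that the multiplicities in Theorem~\ref{T:free} are optimal, and we leave the following open.

\begin{question}
For $d\geq2$, can the factor $\min\{d,k\}$ be removed from Theorem~\ref{T:crit}(ii)?
\end{question}

\subsection{Method and organization}
Section~\ref{s:back} lists the results that we quote. In Section~\ref{s:alg} we use a Wronskian to produce annihilating lists, which reduces Theorem~\ref{T:free} to Theorem~\ref{T:crit}. Section~\ref{s:transfer} contains a transfer principle: an estimate that holds on a factor $Z_\cA$ persists when the same subgroups are added to its hypothesis and to its conclusion. This allows us to use nilsystems in systems for which no nilfactor is characteristic. In Section~\ref{s:main} we derive Theorem~\ref{T:crit}(ii) from two propositions, which are proved in Sections~\ref{s:sep} and~\ref{s:nil}. PET induction enters only qualitatively, through \cite{DFKS}, and this is why the degrees disappear. Theorem~\ref{T:sharp} is proved in Section~\ref{s:sharp}, by grouping the polynomials according to the degrees of their differences. The lower bounds are in Section~\ref{s:lower}.

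\subsection{Definitions and notation}
Probability spaces are standard, and functions are real valued except in Section~\ref{s:lower}. Adding a common polynomial to the $p_i$, or a constant to one of them, affects none of our statements. So we assume $p_i(0)=0$ when convenient. A subgroup of $\Z^d$ is \emph{saturated} if it contains all the integer points of its span.

A \emph{list} consists of finitely many subgroups with multiplicities in $\N\cup\{\infty\}$. We write $(\cH,\cA)$ for the union of two lists, with multiplicities added, and $\cL^{\times t}$ for $t$ copies of $\cL$. The list $M\cL$ is obtained by multiplying each entry by the integer $M$. The list $\cA+\cB$ consists of the sums of an entry of $\cA$ and an entry of $\cB$.

We write $\bx=(x_1,\dots,x_r)$, $\bn=(n_1,\dots,n_r)$ and $p(\bn)=(p(n_1),\dots,p(n_r))$. The derivative in the variable $x_l$ and the direction $e\in\R^d$ is $\partial_e^{(l)}$. If the $p_i$ have degree at most $D$, the substitution
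\begin{equation}\label{curve}
n=(t^{w_1},\dots,t^{w_L}),\qquad w_a=(D+1)^L+(D+1)^{L-a},
\end{equation}
sends their monomials to distinct powers of $t$, in the same order. It therefore preserves $c_{i,j}$ and $H_{i,j}$, and it sends relations to relations.

\section{Background material}\label{s:back}

\subsection{Averages}
Multiple polynomial averages in any number of variables converge in $L^2$ along every F\o lner sequence, to a limit that does not depend on the sequence \cite{W,ZK}. Applying this to products of F\o lner sets in which one factor grows very fast, we see that iterated averages of this kind equal the joint average. We exchange their order freely.

\subsection{Host--Kra factors}
Let a finitely generated abelian group act on $(X,\mu)$, and let $\cH=(H_1,\dots,H_s)$ be a finite list of subgroups. The \emph{cube system} $X_\cH$ is $X^{\{0,1\}^s}$ with the diagonal action and the measure given by
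\[
\int\bigotimes_\epsilon f_\epsilon\,d\mu_\cH=\E_{h\in H_1\times\dots\times H_s}\int\prod_\epsilon T_{\epsilon\cdot h}f_\epsilon\,d\mu .
\]
This measure is invariant under the reflections of the cube, and under $H_a$ acting only on the coordinates with $\epsilon_a=0$. With $f^\otimes=\bigotimes_\epsilon f$, one sets $\|f\|_\cH^{2^s}=\int f^\otimes d\mu_\cH$. The factor $Z_\cH$ is determined by the property that $\E(f|Z_\cH)=0$ if and only if $\|f\|_\cH=0$. For an infinite list, $Z_\cH$ is the join over its finite sublists, and $\|f\|_\cH=0$ means $\E(f|Z_\cH)=0$. We use the following standard facts (see \cite{H,HK,TZ} and \cite[Lemma~2.4]{DKS}).

\begin{enumerate}[(Z1)]
\item The order of the entries is irrelevant, $Z_H=\cI(H)$, and $Z_\cH\subseteq Z_{\cH,\cA}$. An entry may be replaced by a subgroup with the same invariant sets and, if there are at least two entries, by a subgroup of finite index.
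\item $\|f\|_{\cH,\cA}^{2^s}=\|f^\otimes\|_\cA$, where the right side is computed in $X_\cH$.
\item The \emph{dual functions} $\E_h\prod_{\epsilon\neq0}T_{\epsilon\cdot h}f_\epsilon$ span a dense subspace of $L^2(Z_\cH)$. If for some vertex $\epsilon$ the function $f(x_\epsilon)$ agrees $\mu_\cH$-a.e.\ with a function of the other coordinates, then $f$ is $Z_\cH$-measurable.
\item If $\cF$ is a factor of $X$, then $Z_\cH(\cF)=\cF\cap Z_\cH(X)$, and the conditional expectations onto $\cF$ and onto $Z_\cH(X)$ commute.
\end{enumerate}

\begin{theorem}[{\cite[Theorem~1.15]{TZ}}]\label{T:TZ}
$Z_\cA\cap Z_\cB\subseteq Z_{\cA+\cB}$ for all non-empty finite lists $\cA$ and $\cB$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~2.5]{DFKS}}]\label{T:DFKS}
Let $\bp$ be non-degenerate. In every $\Z^d$-system, $\Lambda(f_0,\dots,f_k)=0$ if $\|f_0\|_{\{G_{0,j}^{\times\infty}\}_{1\leq j\leq k}}=0$.
\end{theorem}

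\subsection{Nilsystems}\label{ss:nil}
A $\Z^d$-nilsystem is a nilmanifold on which $\Z^d$ acts through a homomorphism to the nilpotent group. We need the following facts (see \cite{HKbook,L05}, and \cite[Theorem~2.6]{DKS} for the first one).

\begin{enumerate}[(N1)]
\item An ergodic $\Z^d$-system with $X=Z_{(\Z^d)^{\times t}}$ is an inverse limit of nilsystems.
\item In an ergodic nilsystem, a finite index subgroup that preserves each connected component acts minimally and uniquely ergodically on each of them.
\item A connected nilsystem can be written as $N/\Gamma$, with $N$ connected and simply connected and the $T_x$ unipotent affine maps. The orbit of $o=\Gamma$ is $T_xo=g_0(x)\Gamma$, where $g_0(0)=1$ and $\log g_0$ is a polynomial map.
\item For a polynomial orbit indexed by $\Z^e$ in a nilmanifold, there is $M\geq1$ such that along each coset of $M\Z^e$ the orbit lies in a connected subnilmanifold and is well distributed there.
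\item For a nilsystem $X$ and a polynomial $q\colon\Z^L\to\Z^d$, there is $s$ such that all the points $(T_{q(n+\epsilon\cdot h)}x)_{\epsilon\in\{0,1\}^s}$ lie in a compact set on which each coordinate is a continuous function of the others.
\end{enumerate}

\section{Annihilating lists}\label{s:alg}

\begin{proposition}\label{P:alg}
With $m=\binom{k+1}2$, the lists $\{G(c_{i,j})^{\times m}\}_{i<j}$ and $\{H_{i,j}^{\times m^{2d}}\}_{i<j}$ annihilate $\bp$.
\end{proposition}

Theorem~\ref{T:free} follows at once from this proposition and Theorem~\ref{T:crit}(ii).

\begin{proof}
By \eqref{curve} we may assume that $L=1$. Fix $r$, and let $R$ be the ring of differential operators with constant coefficients on $(\R^d)^r$. Let $J\subseteq R$ be the ideal of operators that kill every component of every relation of order $r$. For $K\leq\Z^d$, let $\fa(K)$ be the ideal generated by the $\partial_v$ with $v\in K^r$.

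Let $K$ be a saturated subgroup that contains no $H_{i,j}$. Let $w_{i,j}$ be the highest non-constant coefficient of $p_j-p_i$ outside the span of $K$, and let $A_{i,j}\geq1$ be its degree. We claim that
\begin{equation}\label{ideal}
\prod_{i<j}\fa(G(w_{i,j}))^m\subseteq J+\fa(K).
\end{equation}

Put $P_i=\partial_{p_i(\bn)}\in R[\bn]$. By Taylor's formula, \eqref{rel} reads $\sum_ie^{P_i}Q_i=0$. Let $\delta=\sum_l\lambda_l\,\partial/\partial n_l$, with indeterminates $\lambda_l$, and apply $\delta^u$ for $0\leq u\leq k$. Cramer's rule shows that
\[
W=\det\big(e^{-P_i}\delta^ue^{P_i}\big)_{0\leq u,i\leq k}\in R[\bn,\lambda]
\]
kills each $e^{P_i}Q_i$, and hence each $Q_i$. So all the coefficients of $W$ lie in $J$.

Now work in the integral domain $R/\fa(K)$. There the top homogeneous part of $W$ in $\bn$ is that of $\prod_{i<j}\delta(P_j-P_i)$. Indeed, let $y_i=\rho_ie^{P_i}$ with nonzero rational functions $\rho_i$ of $\bn$. Then the Wronskian with respect to $\delta$ satisfies
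\[
\operatorname{Wr}(y_0,\dots,y_k)=\prod_iy_i\cdot\prod_{i<j}\delta(P_j-P_i)\cdot(1+\text{a term of negative degree in }\bn).
\]
This follows by induction from the identity $\operatorname{Wr}(y_0,\dots,y_k)=y_0^{k+1}\operatorname{Wr}(\delta(y_1/y_0),\dots,\delta(y_k/y_0))$, because $\delta\rho/\rho$ always has negative degree and $\delta(P_j-P_0)$ does not. Evaluating the top part at $\bn=(1,\dots,1)$ and dividing by $\prod A_{i,j}$, we get
\[
\prod_{i<j}\Big(\sum_l\lambda_l\partial^{(l)}_{w_{i,j}}\Big)\in J+\fa(K)\qquad\text{for all }\lambda\in\R^r.
\]

To deduce \eqref{ideal}, suppose that $\ell_1,\dots,\ell_m$ are linear maps from $\R^r$ to a commutative $\R$-algebra and that $\ell_1(\lambda)\cdots\ell_m(\lambda)\equiv0$. Let $g=\ell_2\cdots\ell_m$ and write $g(\lambda+t\lambda')=\sum_{u<m}g_ut^u$. Comparing powers of $t$ in $(\ell_1g)(\lambda+t\lambda')=0$ gives $\ell_1(\lambda)^{u+1}g_u=0$, by induction on $u$. In particular $\ell_1(\lambda)^mg(\lambda')=0$. By polarization, $g$ vanishes modulo the annihilator of $\fa_1^m$, where $\fa_a$ is the ideal generated by the range of $\ell_a$. Repeating the argument in that quotient gives $\fa_1^m\fa_2^{m-1}\cdots\fa_m=0$. This proves \eqref{ideal}.

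The case $K=\{0\}$ is the first assertion. For the second, let $\fa=\prod_{i<j}\fa(H_{i,j})$. We show by downward induction on the rank that
\[
\fa^{\,m^{2(d-\operatorname{rank}K)}}\subseteq J+\fa(K)
\]
for every saturated $K$. This is clear if $K$ contains some $H_{i,j}$. Otherwise let $K_{i,j}$ be the saturation of $K+G(w_{i,j})$. By \eqref{ideal}, $\prod_{i<j}(J+\fa(K_{i,j}))^m\subseteq J+\fa(K)$, and the induction hypothesis applies to each of these $m^2$ factors. Finally take $K=\{0\}$.
\end{proof}

\section{A transfer principle}\label{s:transfer}

\subsection{Splitting extensions}
The next construction is a variant of Host's magic extensions \cite{H}. Related extensions appear in \cite{A,DKKST2,Leng}.

Fix a finite list $\cH=(H_1,\dots,H_s)$ in $\Z^d$. Let $\widetilde G=\Z^d\times\widetilde H_1\times\dots\times\widetilde H_s$, where $\widetilde H_a$ is a copy of $H_a$, and put $\tH=(\widetilde H_1,\dots,\widetilde H_s)$. A $\Z^d$-system $X_0=X$ becomes a $\widetilde G$-system when $\widetilde H_a$ acts as $H_a$. Given the $\widetilde G$-system $X_n$, let $X_{n+1}$ be the probability space $(X_n)_{\tH}$, on which $\Z^d$ acts diagonally and $\widetilde H_a$ acts only on the coordinates with $\epsilon_a=0$. The coordinate $\epsilon=0$ is a $\widetilde G$-factor map onto $X_n$. Let $\widetilde X$ be the inverse limit.

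\begin{lemma}\label{L:split}
For every list $\cA$ in $\Z^d$, we have $Z_{\tH,\cA}(\widetilde X)=Z_{\tH}(\widetilde X)\vee Z_\cA(\widetilde X)$.
\end{lemma}

\begin{proof}
We may assume that $\cA$ has $t<\infty$ entries. The right side, call it $\mathcal D$, is contained in the left side by (Z1). Let $|f|\leq1$ and $\E(f|\mathcal D)=0$, and put $f_n=\E(f|X_n)$. By (Z2),
\[
\|f_n\|_{\tH,\cA}^{2^{s+t}}=\int_{X_{n+1}}f_n(x_0)\prod_{\epsilon\neq0}f_n(x_\epsilon)\cdot\Psi_n,
\]
where $\Psi_n$ is the dual function of $f_n^\otimes$ for the list $\cA$. The function $f_n(x_\epsilon)$ is $\widetilde H_a$-invariant when $\epsilon_a=1$, and $\Psi_n$ is $Z_\cA$-measurable. Hence the integral is at most $\|\E(f_n|\mathcal D)\|_1$, which tends to $0$. So $\|f\|_{\tH,\cA}=0$.
\end{proof}

A first consequence is a relative concatenation theorem, of the kind proved in \cite{DKKST2}.

\begin{lemma}\label{L:relcon}
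$Z_{\cH,\cA}\cap Z_{\cH,\cB}\subseteq Z_{\cH,\cA+\cB}$ for all non-empty lists $\cH,\cA,\cB$.
\end{lemma}

\begin{proof}
By (Z4) we may take the lists finite and work in $\widetilde X$, with $\tH$ in place of $\cH$. Let $\cC=\cA+\cB$, and let $f$ be bounded, measurable for both factors on the left, and orthogonal to $Z_{\tH,\cC}$. By (Z4) it suffices to show that $f=0$. By Lemma~\ref{L:split}, this follows if $\int fb\chi=0$ for all $b\in L^\infty(Z_{\tH})$ and $\chi\in L^\infty(Z_\cA)$.

Subtracting $\E(\chi|Z_{\tH,\cC})$ from $\chi$ does not change the integral, so we may assume that $\|\chi^\otimes\|_\cC=0$ in $\widetilde X_{\tH}$. As $\chi^\otimes$ is $Z_\cA$-measurable, Theorem~\ref{T:TZ} and (Z4) give $\|\chi^\otimes\|_\cB=0$. Thus $\chi$ is orthogonal to $Z_{\tH,\cB}$, and in particular to $fb$.
\end{proof}

\subsection{The system of polynomial orbits}
Let $\cG$ be the group of polynomials $\Z^L\to\Z^d$ of degree at most $\max_i\deg p_i$. It is free abelian of finite rank. For a $\Z^d$-system $X$, let $\Omega=\Omega(X)=X^\cG$, and write $f[q]$ for the function $\omega\mapsto f(\omega_q)$. We give $\Omega$ the measure $\nu$ determined by
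\[
\int\prod_jf_j[q_j]\,d\nu=\E_{n\in\Z^L}\int\prod_jT_{q_j(n)}f_j\,d\mu
\]
(compare the polynomial Furstenberg joinings of \cite{HSY}). In particular $\Lambda(f_0,\dots,f_k)=\int\prod_if_i[p_i]\,d\nu$. The formulas
\[
U_uf[q]=f[q+u]\quad(u\in\cG),\qquad S_hf[q]=f[q(\cdot+h)]\quad(h\in\Z^L)
\]
define measure preserving actions, and $S_hU_u=U_{u(\cdot+h)}S_h$. We regard $\Omega$ as a $\Z^d$-system through the constant polynomials. This is the coordinatewise action of $T$, and it commutes with $S$. Any action on $X$ that commutes with $T$ also acts on $\Omega$ coordinatewise.

\begin{lemma}\label{L:omega}
\begin{enumerate}[\rm(i)]
\item $\Omega(X_\cH)=\Omega(X)_\cH$ for every finite list $\cH$ in a finitely generated abelian group whose action on $X$ extends $T$.
\item If $F\in L^2(\nu)$ is invariant under $K\leq\Z^d$, then $U_uF=F$ for every $K$-valued $u\in\cG$.
\end{enumerate}
\end{lemma}

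\begin{proof}
Part (i) is an exchange of the averages over $n$ and over $h$. For (ii), let $\widehat K\supseteq K$ be the group of $K$-valued elements of $\cG$. Let $F$ be a linear combination of products $\prod f_j[q_j]$, and let $F(n)$ be the same combination of the functions $\prod T_{q_j(n)}f_j$. Exchanging the averages,
\[
\|\E(F|\cI(\widehat K))\|_2^2=\E_n\E_{u\in\widehat K}\int F(n)\,T_{u(n)}F(n)\,d\mu=\E_n\|\E(F(n)|\cI(K))\|_2^2 .
\]
The same computation with $K$ in place of $\widehat K$ gives the same value. Such $F$ are dense, so $\cI(\widehat K)=\cI(K)$ in $\Omega$.
\end{proof}

For $p\in\cG$ we define two $\Z^d$-factors of $\Omega$. The first, $\cX_p$, is generated by the coordinate $\omega_p$ and is a copy of $X$. The second is $\cN_p=U_p\cN_0$, where $\cN_0$ is the factor $Z_{(\Z^L)^{\times\infty}}$ of the action $S$. Since $f[0]$ is $S$-invariant, $\cX_p\subseteq\cN_p$. A factor map $X'\to X$ pulls each of these factors back into the corresponding factor of $\Omega(X')$.

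\subsection{Transfer}
Let $\cF$ stand for either $\cX$ or $\cN$. We write $\cA\Rightarrow_\cF\cL$ if, for every $\Z^d$-system $X$ and all $F_i\in L^\infty(\cF_{p_i}\cap Z_\cA(\Omega))$,
\[
\int F_0\cdots F_k\,d\nu=0\quad\text{whenever }\|F_i\|_\cL=0\text{ for some }i.
\]
Thus $\cL$ controls $\bp$ exactly when $(\{0\})\Rightarrow_\cX\cL$. By (Z4), the relation $\Rightarrow_\cF$ is transitive, and it suffices to verify it for the finite sublists of $\cA$. The next lemma is close in spirit to the seminorm smoothing of Frantzikinakis and Kuca \cite{FK}.

\begin{lemma}[Transfer]\label{L:transfer}
If $\cA\Rightarrow_\cF\cL$, then $(\cH,\cA)\Rightarrow_\cF(\cH,\cL)$ for every list $\cH$.
\end{lemma}

\begin{proof}
We may assume that $\cH$ has $s<\infty$ entries. Let $F_i\in L^\infty(\cF_{p_i}\cap Z_{\cH,\cA})$ with, say, $\|F_0\|_{\cH,\cL}=0$.

By Lemma~\ref{L:omega}(i), the splitting extension of $\Omega(X)$ is $\Omega(\widetilde X)$. The splitting extension of $\cF_{p_i}$ is a $\widetilde G$-factor $\widetilde\cF_i$ of it. This factor is generated by pull-backs of $\cF_{p_i}$ under $\Z^d$-factor maps $\widetilde X\to X$, so it lies in the factor $\cF_{p_i}$ of $\Omega(\widetilde X)$. By Lemma~\ref{L:split}, applied to $\widetilde\cF_i$, and by approximation in one argument at a time, we may assume that
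\[
F_i=b_i\chi_i,\qquad b_i\in L^\infty(Z_{\tH}),\qquad\chi_i\in L^\infty(\widetilde\cF_i\cap Z_\cA).
\]
We may also assume that $\|\chi_0\|_{\tH,\cL}=0$. Indeed, the operator $1-\E(\cdot|Z_{\tH,\cL})$ fixes the original $F_0$, and it sends $b\chi$ to $b\cdot(\chi-\E(\chi|Z_{\tH,\cL}))$.

In $\Omega(\widetilde X)_{\tH}=\Omega(\widetilde X_{\tH})$, the function $\chi_i^\otimes$ is measurable for $\cF_{p_i}\cap Z_\cA$, and $\|\chi_0^\otimes\|_\cL=0$. The hypothesis therefore gives
\[
\|\chi_0\cdots\chi_k\|_{\tH}^{2^s}=\int\chi_0^\otimes\cdots\chi_k^\otimes=0.
\]
So $\chi_0\cdots\chi_k$ is orthogonal to $b_0\cdots b_k$.
\end{proof}

\section{Characterizing the controlling seminorms}\label{s:main}

\subsection{The ingredients}
The first ingredient applies to the factors $\cN_p$. For the smaller factors $\cX_p$, it is the qualitative form of \cite[Theorem~1.18]{KKS}.

\begin{proposition}[Separating the polynomials]\label{P:sep}
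For every non-degenerate family $\bp$ with $k\geq1$, we have $(\{0\})\Rightarrow_\cN\{H_{i,j}^{\times\infty}\}_{i<j}$.
\end{proposition}

\begin{proposition}[The nilpotent case]\label{P:nil}
Let the non-empty finite list $\cL$ annihilate $\bp$, and let $X=Z_{(\Z^d)^{\times t}}(X)$ for some $t$. If there is $i$ such that $\|f_i\|_{M\cL}=0$ for all $M\geq1$, then $\Lambda(f_0,\dots,f_k)=0$.
\end{proposition}

We also need two short lemmas. Assume that $p_i(0)=0$ for all $i$. For a saturated subgroup $K$, call $i$ and $j$ equivalent if $p_i-p_j$ is $K$-valued. We call the classes \emph{$K$-clusters}.

\begin{lemma}\label{L:sub}
Let $\cL$ annihilate $\bp$, let $C$ be a $K$-cluster with $|C|\geq2$, and let $i\in C$. Then the list $\cL_K$ of the entries of $\cL$ contained in $K$ is non-empty, and it annihilates the $K$-valued family $(p_j-p_i)_{j\in C}$.
\end{lemma}

\begin{proof}
Choose vectors $e_1,\dots,e_u\notin K$, one from each of the other entries of $\cL$. Choose a linear form $\xi$ on $\R^d$ that vanishes on $K$ and on no $e_a$. Extend a relation $(Q_j)_{j\in C}$ of the smaller family to $(\R^d)^r$ through a linear projection onto the span of $K$. The polynomials $\xi(x_1)^uQ_j$, $j\in C$, together with $0$ for $j\notin C$, form a relation of $\bp$.

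Let $Q'$ be a derivative of $Q_j$ along $\cL_K$. Then $\partial^{(1)}_{e_1}\cdots\partial^{(1)}_{e_u}(\xi(x_1)^uQ')=0$. On the span of $K^r$ the left side equals $u!\prod_a\xi(e_a)\,Q'$, so $Q'=0$. Since there are nonzero constant relations, $\cL_K$ is not empty.
\end{proof}

\begin{lemma}\label{L:nilweight}
If $X=Z_{K^{\times t}}(X)$ and $q\in\cG$ is $K$-valued, then $\cX_{p+q}\subseteq\cN_p$ for every $p\in\cG$.
\end{lemma}

\begin{proof}
We may take $p=0$. The assertion then concerns only the coordinates $\omega_{q(\cdot+h)}$, and so only the $K$-action. A function whose $S$-seminorms all vanish has the same property over almost every $K$-ergodic component of $X$. We may therefore assume that $X$ is ergodic and, by (N1), that it is a nilsystem. By (N5), in a cube system of $S$ of large dimension, the value of $f[q]$ at one vertex is a function of the other vertices. Now apply (Z3).
\end{proof}

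\subsection{Proof of Theorem~\ref{T:crit}(ii) assuming Propositions~\ref{P:sep} and~\ref{P:nil}}
A \emph{flat} is the saturation of a non-empty sum of groups $H_{i,j}$. The \emph{height} of a flat $K$ is the largest $r$ for which there is a chain of flats $K_1\subsetneq\dots\subsetneq K_r=K$. Along a chain the rank increases and the number of clusters decreases. So all heights are at most $\kappa=\min\{d,k\}$. Let $\cK_r$ be the list of the flats of height at least $r$, each with infinite multiplicity.

\medskip
\noindent\textbf{Claim.} If $K$ is a flat of height $r$, then $K^{\times\infty}\Rightarrow_\cX(\cL,\cK_{r+1})$.
\medskip

To prove the claim we may assume that $X=Z_{K^{\times t}}(X)$. Let $\|f_i\|_{\cL,\cK_{r+1}}=0$, and let $\cW$ be the list of the groups $H_{j,j'}\not\subseteq K$, each with infinite multiplicity. For such a group, $K+H_{j,j'}$ has finite index in a flat of height greater than $r$. By Lemma~\ref{L:relcon} and (Z1),
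\[
Z_{\cL,\cW}=Z_{\cL,\cW}\cap Z_{\cL,K^{\times t}}\subseteq Z_{\cL,\cK_{r+1}},
\]
so $\|f_i\|_{\cL,\cW}=0$.

If there is only one $K$-cluster, then $\Lambda=0$ by Lemma~\ref{L:sub} and Proposition~\ref{P:nil} for the $K$-action. Otherwise, put $F_C=\prod_{j\in C}f_j[p_j]$ for each cluster $C$, and let $p_C$ be one of its polynomials. By Lemma~\ref{L:nilweight}, $F_C$ is $\cN_{p_C}$-measurable. Let $C$ be the cluster of $i$, and let $\cW'$ be a finite sublist of $\cW$ with $w$ entries. By Lemma~\ref{L:omega}(i),
\[
\|F_C\|_{\cW'}^{2^w}=\E_n\int\prod_{j\in C}T_{p_j(n)-p_i(n)}f_j^\otimes\,d\mu_{\cW'} .
\]
If $C=\{i\}$, this equals $\|f_i\|_{\cW'}^{2^w}=0$. If $|C|\geq2$, it vanishes by Lemma~\ref{L:sub} and Proposition~\ref{P:nil}. Indeed, $X_{\cW'}$ coincides with its factor $Z_{K^{\times t}}$ by (Z4), and $\|f_i^\otimes\|_{M\cL_K}=0$ for all $M$ by (Z1) and (Z2). Thus $\|F_C\|_\cW=0$. Proposition~\ref{P:sep}, applied to the family $(p_C)_C$, gives $\Lambda=\int\prod_CF_C\,d\nu=0$. This proves the claim.

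We now show by induction on $r$ that $(\cL^{\times(r-1)},\cK_r)$ controls $\bp$. For $r=1$ this follows from Proposition~\ref{P:sep}. Assume it for $r$, and let $K_1,\dots,K_u$ be the flats of height exactly $r$. By the claim and Lemma~\ref{L:transfer}, for each $a$ the list
\[
\big(\cL^{\times r},\ \cK_{r+1},\ \{K_b^{\times\infty}\}_{b\neq a}\big)
\]
controls $\bp$. If $u\leq1$, the inductive step is complete. If $u\geq2$, the projections onto the $u$ corresponding factors commute, so each $f_i$ may be replaced by its projection onto their intersection. By repeated use of Lemma~\ref{L:relcon}, this intersection lies in $Z_{\cL^{\times r},\cK_{r+1},\cC}$, where the entries of $\cC$ are sums $\sum_aK_{b(a)}$ with $b(a)\neq a$ for all $a$. Such a sum involves two distinct flats of height $r$, so it has finite index in a flat of greater height. By (Z1), the list $\cC$ is absorbed by $\cK_{r+1}$, which completes the induction.

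The list $\cK_{\kappa+1}$ is empty, so $\cL^{\times\kappa}$ controls $\bp$. \qed

\section{Proof of Proposition~\ref{P:sep}}\label{s:sep}

We first extend Theorem~\ref{T:DFKS} to the factors $\cN_p$. The idea of writing nilpotent weights as correlations for an auxiliary commuting action comes from \cite{F15}.

\begin{lemma}\label{L:lead}
Let $F_j\in L^\infty(\cN_{p_j})$. If $\|F_0\|_{\{G_{0,j}^{\times\infty}\}_{1\leq j\leq k}}=0$, then $\int F_0\cdots F_k\,d\nu=0$.
\end{lemma}

\begin{proof}
After applying $U_{-p_0}$ we have $p_0=0$. By approximation and (Z4), we may assume that $F_0$ is measurable for the factor $Z_{(\Z^L)^{\times s}}$ of $S$, for some $s$. The product $F_1\cdots F_k$ is measurable for the $S$-factor
\[
\bigvee_{j\geq1}\ \bigvee_{a\in\Z^L}\cN_{p_j(\cdot+a)} .
\]
By (Z3) and (Z4), it suffices to show that $F_0$ is orthogonal to the dual functions of this $S$-factor. Products of functions $U_{p_j(\cdot+a)}\Psi$, where $\Psi$ is a dual function of $S$, span a dense subspace of it. So it suffices to show that
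\begin{equation}\label{dual}
\E_{h\in(\Z^L)^s}\int F_0\prod_\alpha U_{q_\alpha(h)}S_{\ell_\alpha(h)}\Psi_\alpha\,d\nu=0 .
\end{equation}
Here $\alpha$ runs over a finite set, $\ell_\alpha(h)$ is a non-empty sum of distinct variables among $h_1,\dots,h_s$, and
\[
q_\alpha(h)=p_{j_\alpha}(\cdot+a_\alpha+\ell_\alpha(h))\in\cG,\qquad j_\alpha\geq1,\qquad
\Psi_\alpha=\E_{y_\alpha}\prod_{\epsilon\neq0}S_{\epsilon\cdot y_\alpha}\phi_{\alpha,\epsilon}.
\]

Let $Y$ be the free abelian group in which $y=(y_\alpha)_\alpha$ varies. Consider the bounded random arrays
\[
\xi_0(u,y)=U_uF_0,\qquad\xi_{\alpha,\epsilon}(u,y)=U_uS_{\epsilon\cdot y_\alpha}\phi_{\alpha,\epsilon},\qquad(u,y)\in\cG\times Y.
\]
Their joint law is invariant under shifts in $u$. Averaging it over shifts in $y$ and taking a weak limit, we obtain a $(\cG\times Y)$-system. Call its action $V$, and let $\xi_0$ and $\xi_{\alpha,\epsilon}$ also denote the coordinate functions at the origin. Choose a homomorphism $\ell_{\alpha,\epsilon}$ with values in $Y$ such that $\epsilon\cdot(\ell_{\alpha,\epsilon}(h))_\alpha=\ell_\alpha(h)$. This is possible because $\epsilon\neq0$. The left side of \eqref{dual} is then
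\[
\E_h\int\xi_0\prod_{\alpha,\epsilon}V_{(q_\alpha(h),\,\ell_{\alpha,\epsilon}(h))}\xi_{\alpha,\epsilon}.
\]

This is a polynomial average for an abelian action, and its iterates are non-constant. We merge the iterates that differ by a constant. The coefficients of $q_\alpha$ of top degree in $h$ are constant polynomials, and they have the same span as $G_{0,j_\alpha}$. Since $\ell_{\alpha,\epsilon}$ is linear, the group of top coefficients of $(q_\alpha,\ell_{\alpha,\epsilon})$ projects to a finite index subgroup of $G_{0,j_\alpha}$ in $\cG$. The function $\xi_0$ is $Y$-invariant and generates the same $\cG$-system as $F_0$. So the seminorm of $\xi_0$ in Theorem~\ref{T:DFKS} vanishes, and \eqref{dual} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:sep}]
Let $\cW=\{H_{i,j}^{\times\infty}\}_{i<j}$. We prove that $(K)\Rightarrow_\cN\cW$ for every saturated $K$, by downward induction on the rank. The proposition is the case $K=\{0\}$. If $K$ contains some $H_{i,j}$, then $Z_K\subseteq Z_\cW$ and there is nothing to prove.

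Otherwise write $\Z^d=K\oplus K'$, and let $p_i'$ be the $K'$-component of $p_i$. The family $(p_i')$ is non-degenerate. Let $G'_{i,j}\subseteq K'$ be its groups of top coefficients. By Lemma~\ref{L:omega}(ii), a $K$-invariant function that is measurable for $\cN_{p_i}$ is also measurable for $\cN_{p'_i}$. So Lemma~\ref{L:lead}, used at every index, and Theorem~\ref{T:TZ} give
\[
(K)\Rightarrow_\cN\{(K+G'_{i,j})^{\times\infty}\}_{i<j}.
\]
Each $K+G'_{i,j}$ is saturated and has larger rank than $K$. By the induction hypothesis and Lemma~\ref{L:transfer}, the entries of any finite sublist of the right side can be replaced by $\cW$, one at a time. Since $(\cW,\cW)=\cW$, we get $(K)\Rightarrow_\cN\cW$.
\end{proof}

\section{Proof of Proposition~\ref{P:nil}}\label{s:nil}

\subsection{Reduction to connected nilsystems}\label{ss:red}
The condition that $\|f_i\|_{M\cL}=0$ for all $M$ passes to almost every ergodic component and, by (Z4), to conditional expectations onto factors. By (N1) we may therefore assume that $X$ is an ergodic nilsystem. Let $M_0\Z^d$ preserve each of its components. Split $\Z^L$ into cosets $n_0+M_1\Z^L$ on which $p_j(n)-p_j(n_0)\in M_0\Z^d$ for all $j$. We treat each coset and each component separately, with the acting group $M_0\Z^d$, the functions $T_{p_j(n_0)}f_j$, and the family $p_j(n_0+M_1n)-p_j(n_0)$. The relations of this family are translates of those of $\bp$, and its leading coefficients are multiples of the $c_{i,j}$.

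So, by (N2), we assume from now on that $X=N/\Gamma$ is connected and ergodic, as in (N3). Let $\fn$ be the Lie algebra of $N$, with the rational structure given by $\Gamma$.

\subsection{A Lie algebra of polynomial maps}
The next lemma starts with a factorization of the type used in \cite{GT,L10}.

\begin{lemma}\label{L:V}
There are a finite dimensional, rational, translation invariant Lie algebra $\cV$ of polynomial maps $\R^d\to\fn$, an element $g\in\exp\cV$, and $M\geq1$ with the following properties.
\begin{enumerate}[\rm(i)]
\item $T_xo=g(x)\Gamma$ for all $x\in M\Z^d$.
\item Let $B\leq N^{k+1}$ be connected and rational, with Lie algebra $\fb$, and let $y_0,\dots,y_k\in\Z^d$. Suppose that $(T_{x+y_i}o)_i\in B\Gamma^{k+1}$ for all $x$ in a finite index subgroup of $\Z^d$. Then $(\psi(x+y_i))_i\in\fb$ for all $\psi\in\cV$ and $x\in\R^d$.
\item If $T_c$ is ergodic, then the ideal of $\cV$ generated by $\partial_c\cV$ contains $\partial_e\cV$ for every $e\in\R^d$.
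\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial maps $\R^d\to\fn$ of degree at most $\deg\log g_0$ generate a finite dimensional rational nilpotent Lie algebra. Let $P$ be its group. Write $g_0=g\gamma$, where $\gamma\in P(\Q)$ and $g$ lies in a connected rational subgroup $V_0$ of the least possible dimension. Then:
\begin{itemize}
\item[$(*)$] If $\pi\colon V_0\to P'$ is a rational homomorphism of simply connected nilpotent groups, $B\leq P'$ is connected and rational, and $\pi(g)\in B\gamma'$ with $\gamma'\in P'(\Q)$, then $\pi(V_0)\subseteq B$.
\end{itemize}
Indeed, otherwise some nonzero rational homomorphism $\theta\colon V_0\to\R$ vanishes on $\pi^{-1}(B)$. It is constant on the complex points of the coset $\pi^{-1}(B\gamma')$, and this coset is defined over $\Q$. So $\theta(g)$ is fixed by all automorphisms of $\C$, and is rational. Then $g\in\ker\theta\cdot V_0(\Q)$, which contradicts minimality.

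Let $\cV$ be generated by the translates of the Lie algebra $\cV_0$ of $V_0$. Applying $(*)$ to evaluation at $0$ shows that $g(0)=\gamma(0)=1$. As $\log\gamma$ has rational coefficients, $\gamma(M\Z^d)\subseteq\Gamma$ for some $M$. This gives (i).

For (ii), apply $(*)$ to $u\mapsto(u(x+y_i))_i$. We get the conclusion for $\psi\in\cV_0$ and $x$ in a lattice. It extends to all $x$ because $\psi$ is a polynomial, and then to translates and brackets.

For (iii), let $V=\exp\cV$, let $\sigma_x$ denote translation by $x$, and let $V_\Gamma=\{u\in V:u(M\Z^d)\subseteq\Gamma\}$. This is a lattice in $V$ that consists of rational points. The map $uV_\Gamma\mapsto(u(x)\Gamma)_{x\in M\Z^d}$ is a continuous injection of the compact space $V/V_\Gamma$. By (i) and minimality of the action, its image contains $(T_xz)_x$ for every $z\in X$. This defines a continuous map $\iota\colon X\to V/V_\Gamma$ with $\iota(o)=gV_\Gamma$ and $\iota T_x=\sigma_x\iota$ for $x\in M\Z^d$.

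Let $\mathcal J$ be the ideal in (iii) and $J=\exp\mathcal J$. This ideal is rational and translation invariant, and $\sigma_{Mc}$ is trivial on $V/J$. Since $T_{Mc}$ is minimal by (N2), the map $X\to V/JV_\Gamma$ induced by $\iota$ is constant. Hence $\sigma_xg\in JgV_\Gamma$ for all $x\in M\Z^d$. Apply $(*)$ to $u\mapsto(u,\sigma_xu)\in V\times V$ and the subgroup $\{(u,u'):u'\in Ju\}$. We find that $\sigma_x\psi-\psi\in\mathcal J$ for $\psi\in\cV_0$ and $x\in M\Z^d$, and therefore for all $x\in\R^d$. So $\partial_e\cV_0\subseteq\mathcal J$, and this inclusion passes to translates and brackets.
\end{proof}

\subsection{Words}
A \emph{word} is a map $\Phi\colon(\R^d)^r\to\fn$, $r\geq1$, given by an iterated bracket of $\psi_1(x_1),\dots,\psi_r(x_r)$, where $\psi_l\in\cV$ and each variable is used once. If $\Phi$ is a word, then so is $\partial^{(l)}_e\Phi$. As $\fn$ is nilpotent, words have bounded degree.

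For a list $\cL=(E_1,\dots,E_s)$ and $A\subseteq\{1,\dots,s\}$, let $\fn_A$ be the span of the values of the maps $\big(\prod_{a\in A}\partial^{(l_a)}_{e_a}\big)\Phi$, where $\Phi$ is a word and $e_a\in E_a$. These subspaces are rational, they decrease as $A$ grows, and $[\fn_A,\fn_{A'}]\subseteq\fn_{A\cup A'}$. By Lemma~\ref{L:V}(i) and minimality, $\fn_\emptyset=\fn$, so they are ideals. We write $\fn_\cL$ for $\fn_{\{1,\dots,s\}}$.

Call a tuple $(\eta_0,\dots,\eta_k)$ of linear forms on $\fn$ \emph{admissible} if there are constants $a_j\in\R^d$ such that, for every word $\Phi$, the tuple $(\eta_j\circ\Phi)_j$ is a relation of the family $(p_j+a_j)_j$.

\begin{lemma}\label{L:crit}
Suppose that $\eta_i(\fn_\cL)=0$ for every admissible tuple, and that $\|f_i\|_{M\cL}=0$ for all $M\geq1$. Then $\Lambda(f_0,\dots,f_k)=0$.
\end{lemma}

\begin{proof}
Let $N_A=\exp\fn_A$ and $N_\cL=\exp\fn_\cL$. We first show that $N_\cL$-invariant functions are $Z_{M\cL}$-measurable, with $M$ as in Lemma~\ref{L:V}. Put $\epsilon^A=\prod_{a\in A}\epsilon_a$. The maps $\epsilon\mapsto\sum_A\epsilon^Av_A$ with $v_A\in\fn_A$ form a rational Lie algebra. Its group $B'$ consists of the products $\prod_Au_A^{\epsilon^A}$ with $u_A\in N_A$, ordered by increasing $|A|$. For $h_a\in ME_a$, Newton's formula
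\[
\log g(x+\epsilon\cdot h)=\sum_A\epsilon^A\Big(\prod_{a\in A}(\sigma_{h_a}-1)\Big)\log g(x)
\]
shows that $(g(x+\epsilon\cdot h))_\epsilon\in B'$. So $\mu_{M\cL}$ is supported on the closed set $B'\Gamma^{\{0,1\}^s}$.

If an element of $B'$ has all its coordinates in $\Gamma$, except possibly the one at $(1,\dots,1)$, then $u_A\in\Gamma$ for every proper subset $A$, by induction on $|A|$. Its last coordinate then lies in $\Gamma N_\cL$. Thus, on the support of $\mu_{M\cL}$, the other coordinates determine the last one modulo $N_\cL$. Now (Z3) gives the assertion.

Next apply (N4) to the orbit $(T_{x+p_j(n)}o)_j$, indexed by $(x,n)\in\Z^{d+L}$, and let $M'$ be the modulus. Fix $n_0\in\Z^L$. For $x\in M'\Z^d$ and $n\in n_0+M'\Z^L$, the points $(T_{x+p_j(n)-p_j(n_0)}o)_j$ lie and are well distributed in a connected subnilmanifold through the base point. Write it as $B\Gamma^{k+1}$, with $B$ connected and rational. Averaging first in $x$ and using (N2), we see that the average of $\int\prod_jT_{p_j(n)}f_j\,d\mu$ over this coset is the integral of $\bigotimes_jT_{p_j(n_0)}f_j$ over $B\Gamma^{k+1}$. (This holds for continuous functions, and then by approximation.)

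By Lemma~\ref{L:V}(ii), $\fb$ contains $(\psi(x+p_j(n)-p_j(n_0)))_j$ for all $\psi\in\cV$, all $x$, and all $n$ in the coset, hence for all $n$. Taking brackets, we see that every tuple $(\eta_j)$ that annihilates $\fb$ is admissible. By hypothesis, $B$ then contains the copy of $N_\cL$ in the $i$-th coordinate. So $T_{p_i(n_0)}f_i$ may be replaced by its projection onto the $N_\cL$-invariant functions. This projection is zero by the first part of the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:nil}]
If $\cL$ annihilates $\bp$, then every member of an admissible tuple vanishes on $\fn_\cL$, by the definition of $\fn_\cL$. Apply Lemma~\ref{L:crit}.
\end{proof}

\section{Proof of Theorem~\ref{T:sharp}}\label{s:sharp}

The hypothesis gives $\cI(H_{i,j})=\cI(\Z^d)$. By Proposition~\ref{P:sep}, (Z1) and approximation, we may assume that $X=Z_{(\Z^d)^{\times t}}(X)$ for some $t$. Let $\cL=(\Z^d)^{\times k}$. Since $k\geq2$, we have $\|f_i\|_{M\cL}=0$ for all $M$. The groups $G(c_{i,j})$ act ergodically on almost every ergodic component. So the reduction of Subsection~\ref{ss:red} leads to a connected nilsystem on which, by (N2), a nonzero multiple of each $c_{i,j}$ acts ergodically. Thus each $c_{i,j}$ satisfies the conclusion of Lemma~\ref{L:V}(iii). By Lemma~\ref{L:crit}, it remains to prove the following.

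\begin{proposition}\label{P:tree}
In this situation, $\deg(\eta_i\circ\Phi)\leq k-1$ for every admissible tuple, every $i$, and every word $\Phi$.
\end{proposition}

We absorb the constants $a_j$ into the $p_j$ and assume, by \eqref{curve}, that $L=1$. For a non-empty set $C\subseteq\{0,\dots,k\}$, put $p_C=p_{\min C}$ and
\[
F_C^\Phi(\bx,\bn)=\sum_{i\in C}\eta_i\Phi\big(\bx+p_i(\bn)-p_C(\bn)\big).
\]
We attach three objects to $C$:
\begin{itemize}
\item $t_C$ is the largest degree of $\eta_i\circ\Phi$, over $i\in C$ and all words $\Phi$;
\item $A_C$ is the largest degree of $p_i-p_j$ with $i,j\in C$, and $A_C=0$ if $|C|=1$;
\item $\Sigma_C$ is the finite set of pairs $(a,\beta)$ such that some $F_C^\Phi$ contains a monomial of total degree $a$ in $\bx$ and $\beta$ in $\bn$.
\end{itemize}
The \emph{$A$-weight} of such a pair, or of such a monomial, is $Aa+\beta$. Ergodicity is used only in the next lemma.

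\begin{lemma}\label{L:exchange}
Let $(a,\beta)\in\Sigma_C$ and $u\leq a$, and let each of $e_1,\dots,e_u$ be one of the $c_{i,j}$. Then there are a word $\Phi$ and indices $l_1,\dots,l_u$ such that $\partial_{e_1}^{(l_1)}\cdots\partial_{e_u}^{(l_u)}$ does not kill the part of $F_C^\Phi$ of bidegree $(a,\beta)$.
\end{lemma}

\begin{proof}
For a polynomial map $\Psi$ with values in $\fn$, let $\lambda(\Psi)$ be the part of $F_C^\Psi(0,\bn)$ of degree $\beta$. By assumption $\lambda(\partial^{(l_1)}_{v_1}\cdots\partial^{(l_a)}_{v_a}\Phi)\neq0$ for some word, indices and directions. It suffices to show that one direction, say $v_1$, can be changed to $e_1$ while the other directions are kept.

By Lemma~\ref{L:V}(iii), $\partial_{v_1}\psi_{l_1}$ is a sum of terms $[\phi_1,[\dots,[\phi_{q-1},\partial_{e_1}\phi_q]\dots]]$ with $q\geq1$ and $\phi_j\in\cV$. Give each $\phi_j$ its own variable. By the Leibniz rule, $\partial^{(l_1)}_{v_1}\cdots\partial^{(l_a)}_{v_a}\Phi$ is a sum of maps, each obtained from some
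\[
\partial^{(l'_1)}_{e_1}\partial^{(l'_2)}_{v_2}\cdots\partial^{(l'_a)}_{v_a}\Phi',\qquad\Phi'\text{ a word},
\]
by identifying variables. Identifying variables $x_l$ in $\Psi$ identifies the corresponding $n_l$ in $\lambda(\Psi)$. So $\lambda$ cannot vanish on all of these derivatives of words.
\end{proof}

The next lemma says that cancellation within $C$ costs at most $|C|-1$ powers of $\bx$ in the dominant terms. In Example~\ref{ex:quad}, the three terms attached to $0,n,2n$ have degree $2$ and add up to $2x+2n^2$.

\begin{lemma}\label{L:tree}
If $t_I\geq|I|-1$, then $\Sigma_I\neq\emptyset$. Moreover, for every non-empty $I$ and every $A>A_I$, each $(a,\beta)\in\Sigma_I$ of maximal $A$-weight satisfies $a\geq t_I-|I|+1$.
\end{lemma}

\begin{proof}
We use induction on $|I|$. The case $|I|=1$ is clear, and there is nothing to prove if $t_I<|I|-1$. So let $|I|\geq2$, $t=t_I\geq|I|-1$ and $A=A_I\geq1$. It suffices to find one element of $\Sigma_I$ of maximal $A$-weight with $a\geq t-|I|+1$. Indeed, for $A'>A$, every element of maximal $A'$-weight has a first coordinate at least as large.

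\medskip
\noindent\textbf{Step 1: the dominant classes.}
Partition $I$ into classes $C$ by the relation $\deg(p_i-p_j)<A$. There are at least two classes, and each has $A_C<A$. Let $b_C$ be the coefficient of $n^A$ in $p_C-p_I$. For $C\neq C'$, the vector $b_C-b_{C'}$ is one of the $c_{i,j}$. From now on, weight means $A$-weight.

Choose a class $C_*$ with $t_{C_*}=t$. By induction $\Sigma_{C_*}\neq\emptyset$, and the largest weight $w$ in $\bigcup_C\Sigma_C$ satisfies
\begin{equation}\label{w1}
w\geq A(t-|C_*|+1).
\end{equation}
Call $C$ \emph{active} if $\Sigma_C$ has an element of weight $w$. Then $w\leq At_C$, because the entries of $\bx+p_i(\bn)-p_C(\bn)$ have weight at most $A$. By induction, every $(a,\beta)\in\Sigma_C$ of weight $w$ satisfies
\begin{equation}\label{w2}
a\geq t_C-|C|+1\geq w/A-|C|+1,\qquad\text{and so}\qquad\beta\leq A(|C|-1).
\end{equation}

Let $C_0=C_*$ if $C_*$ is active, and let $C_0$ be any active class otherwise. Let $(a_0,\beta_0)\in\Sigma_{C_0}$ be the element of weight $w$ with the least first coordinate. List the other active classes as $C_1,\dots,C_u$, where each class $C$ is repeated $|C|$ times. Then
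\begin{equation}\label{w3}
a_0-u\geq t-|I|+1\geq0 .
\end{equation}
If $C_0=C_*$, this follows from \eqref{w2} and $u\leq|I|-|C_0|$. Otherwise \eqref{w1} and \eqref{w2} give $a_0\geq t-|C_*|-|C_0|+2$, while $u\leq|I|-|C_*|-|C_0|$.

\medskip
\noindent\textbf{Step 2: isolating $C_0$.}
Apply Lemma~\ref{L:exchange} to $(a_0,\beta_0)\in\Sigma_{C_0}$ with $e_j=b_{C_0}-b_{C_j}$. This gives a word $\Phi$ and indices $l_1,\dots,l_u$. Let $P_C$ be the part of $F_C^\Phi$ of weight $w$, and put $y_l=n_l^A$. We have
\[
F_I^\Phi(\bx,\bn)=\sum_CF_C^\Phi\big(\bx+p_C(\bn)-p_I(\bn),\bn\big),
\]
and the same holds for every other word. So no element of $\Sigma_I$ has weight above $w$, and the part of $F_I^\Phi$ of weight $w$ is
\[
P=\sum_{C\text{ active}}\tau_CP_C,\qquad\text{where $\tau_C$ is the substitution }x_l\mapsto x_l+b_Cy_l\quad(1\leq l\leq r).
\]

The ring $\R[\bx,\bn]$ is a free module over $\R[\bx,y_1,\dots,y_r]$, with the basis $\prod_ln_l^{\rho_l}$, $0\leq\rho_l<A$. Let $\partial_{y_l}$ act on the coefficients in this basis. By \eqref{w2}, $P_C$ has degree at most $|C|-1$ in the $y_l$. Put
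\[
\Delta=\prod_{j=1}^u\Big(\partial_{y_{l_j}}-\partial^{(l_j)}_{b_{C_j}}\Big),
\qquad\text{so that}\qquad
\Delta\tau_CP_C=\tau_C\prod_{j=1}^u\Big(\partial_{y_{l_j}}+\partial^{(l_j)}_{b_C-b_{C_j}}\Big)P_C .
\]
For an active class $C\neq C_0$, exactly $|C|$ of the factors on the right are pure derivatives in the $y_l$, and they kill $P_C$. Therefore
\[
\Delta P=\tau_{C_0}\prod_{j=1}^u\Big(\partial_{y_{l_j}}+\partial_{e_j}^{(l_j)}\Big)P_{C_0}.
\]

Consider the polynomial to which $\tau_{C_0}$ is applied. By the minimality of $a_0$, its part of degree $a_0-u$ in $\bx$ is obtained by applying $\prod_j\partial^{(l_j)}_{e_j}$ to the part of $F^\Phi_{C_0}$ of bidegree $(a_0,\beta_0)$. This is nonzero by the choice of $\Phi$. The substitution $\tau_{C_0}$ preserves the degree in $\bx$, and $\Delta$ does not raise it. So $P$ is nonzero and has degree at least $a_0-u$ in $\bx$. By \eqref{w3}, this is what we needed.
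\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:tree}]
For $I=\{0,\dots,k\}$, admissibility means that $\Sigma_I=\emptyset$. By Lemma~\ref{L:tree}, $t_I<k$.
\end{proof}

This completes the proofs of Theorem~\ref{T:sharp} and Corollary~\ref{C:one}.

\section{Lower bounds}\label{s:lower}

\subsection{Proof of Theorem~\ref{T:crit}(i)}\label{ss:conv}
Suppose that $\cL=(E_1,\dots,E_s)$ does not annihilate $\bp$. Then there is a relation $(Q_j)$ of some order $r$ with $\partial_{v_1}\cdots\partial_{v_s}Q_i\neq0$, for some $i$ and some $v_a\in(E_a)^r$. The equations \eqref{rel} are linear with rational coefficients, so we may take the $Q_j$ with integer coefficients.

\medskip
\noindent\textbf{The system.}
Let $W$ be the dual of the space of polynomials on $\R^d$ of degree at most $\max_j\deg Q_j$. We give it the lattice dual to the polynomials with integer coefficients. The space $W$ is spanned by the evaluations $\delta_x$, and $T_g\delta_x=\delta_{x+g}$ defines a unipotent action of $\Z^d$ that preserves the lattice. Let $N$ be the group of unipotent upper triangular matrices $(u_{a,b})_{0\leq a,b\leq r}$ with $u_{a,b}\in W^{\otimes(b-a)}$, where entries are multiplied by the tensor product. Let $\Gamma$ be its group of integer points. Then $\Z^d$ acts by automorphisms on $X=N/\Gamma$ and preserves the Haar measure.

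The corner $W^{\otimes r}$ is a central subgroup, and each $Q_j$ is a linear form on it with integer values on the lattice. We say that $f$ has \emph{frequency} $Q$ if $f(zx)=e^{2\pi\mathrm iQ(z)}f(x)$ for all $z$ in the corner.

\medskip
\noindent\textbf{Its joinings.}
For any finite family of polynomials $(q_j)$, let $\fb$ be the Lie algebra generated by the tuples $(T_{q_j(n)}v)_j$ with $v\in\fn$. Brackets of entries just above the diagonal are tensor products. Hence $\fb$ consists of the tuples of strictly upper triangular matrices whose $(a,b)$ entry lies in
\[
\fb_{b-a},\qquad\text{where}\quad\fb_u=\operatorname{span}\big\{(\delta_{x_1+q_j(n_1)}\otimes\dots\otimes\delta_{x_u+q_j(n_u)})_j\big\}.
\]
This is an associative algebra, so $B=\exp\fb=1+\fb$. A tuple of linear forms on the corner annihilates $\fb_r$ exactly when it is a relation of order $r$ of $(q_j)$.

We claim that $\E_n\int\prod_jT_{q_j(n)}f_j\,d\mu$ is the integral of $\bigotimes_jf_j$ over the $B$-orbit $Y$ of the base point. Choose $u\in N$ that acts ergodically on $X$, and apply (N4) to $(T_{q_j(n)}(u^t)\Gamma)_j\in Y$. For $t\in M\Z$ and $n$ in a fixed residue class modulo $M$, this orbit is well distributed in a connected subnilmanifold of $Y$. That subnilmanifold contains $(T_{q_j(n)}x)_j$ for all $x\in X$ and all $n$ in the class. Its Lie algebra therefore contains $\fb$, so it is $Y$. Averaging first in $t$ proves the claim.

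\medskip
\noindent\textbf{The functions.}
Take $(q_j)=\bp$. For $z=(z_j)$ in the product of the corners and $y\in Y$, put
\[
\Xi(zy)=e^{2\pi\mathrm i\sum_jQ_j(z_j)}.
\]
This is well defined. Indeed, if $zb$ is an integer point with $b\in B$, then $z$ differs from a lattice point by an element of $\fb_r$. Extend $\Xi$ continuously to $X^{k+1}$, approximate it uniformly by sums of tensor products, and project onto the frequency $(Q_j)_j$. The projection leaves the values on $Y$, which all equal $1$, unchanged. So there are continuous functions $f_j$ of frequency $Q_j$ with $\Lambda(f_0,\dots,f_k)\neq0$.

Now take the family $(\epsilon\cdot h)_\epsilon$, with $h\in E_1\times\dots\times E_s$. If some tensor product of copies of $f_i$ and $\overline{f_i}$ had a nonzero $\mu_\cL$-integral, invariance under $\fb_r$ would give
\[
\sum_\epsilon\pm Q_i(\bx+\epsilon_1\mathbf h_1+\dots+\epsilon_s\mathbf h_s)=0\qquad\text{for all }\mathbf h_a\in(E_a)^r.
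\]
Differentiating once in each $\mathbf h_a$ would give $\partial_{v_1}\cdots\partial_{v_s}Q_i=0$, a contradiction. Hence the real and imaginary parts of $f_i$ have zero $\cL$-seminorm, and $\cL$ does not control $\bp$. \qed

\medskip
When $d=1$, the algebra $\fb$ of the family $(0,Mn)$ does not depend on $M\geq1$. So $\cI(M\Z)=\cI(\Z)$, and almost every ergodic component of this system is totally ergodic. The lower bound therefore also holds if Host--Kra complexity is defined through totally ergodic systems, as in \cite{K}.

\begin{example}\label{ex:det}
Let $e\geq2$, identify $\Z^d$ with the $e\times e$ integer matrices, and let $p_j(a,b)=j\,ab^{\mathsf T}$ for $j=0,1,2$ and $a,b\in\Z^e$. Then $G_{i,j}=H_{i,j}=\Z^d$. The determinant is affine along matrices of rank one, so $(\det,-2\det,\det)$ is a relation of degree $e$. Hence $(\Z^d)^{\times e}$ does not control this family. Thus the multiplicity in Theorem~\ref{T:free}(ii) must grow with $d$, even for $k=2$ and quadratic polynomials. Passing to an ergodic component, we also see that $G(c_{i,j})$ cannot be replaced by $G_{i,j}$ in Theorem~\ref{T:sharp}.
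\end{example}

\subsection{Proof of Theorem~\ref{T:counter}}
For $\omega\in\{\pm1\}^5$ and $A\subseteq\{1,\dots,5\}$, let $\omega^A=\prod_{a\in A}\omega_a$, and put $\pi_\omega=\omega_1\cdots\omega_5$. Let $\mathcal S$ consist of the $13$ subsets of size one or two other than $\{1\}$ and $\{2\}$. In the variables $n$ and $t=(t_A)_{A\in\mathcal S}$, consider the family formed by $jn$, $0\leq j\leq6$, and the $32$ polynomials
\[
q_\omega(n,t)=\ell_\omega(t)+\omega_1(n^4+\pi_\omega n^2)+\omega_2(1-\pi_\omega)n^3,\qquad\ell_\omega(t)=\sum_{A\in\mathcal S}\omega^At_A .
\]
Let $\Theta(x,x')=x^2x'^2(x-x')^2$. The orthogonality of characters, and the formula for a sixth difference, give
\begin{gather}
\frac1{32}\sum_\omega\pi_\omega\big(x+q_\omega(n,t)\big)\big(x'+q_\omega(n',t')\big)=n^4n'^2-2n^3n'^3+n^2n'^4=\Theta(n,n'),\label{theta}\\
\sum_{j=0}^6(-1)^j\binom6j\Theta(x+jn,x'+jn')=720\,\Theta(n,n').\nonumber
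\end{gather}
Together these form a relation of order two and degree $6$.

Now let
\begin{equation}\label{one}
\sum_{j=0}^6Q_j(x+jn)+\sum_\omega R_\omega\big(x+q_\omega(n,t)\big)=0
\end{equation}
be a relation of order one. Suppose that $e=\max_\omega\deg R_\omega\geq2$, and let $\rho_\omega$ be the coefficient of degree $e$ in $R_\omega$. Setting $n=0$ shows that $\sum_\omega\rho_\omega(x+\ell_\omega(t))^e$ does not depend on $t$. So $\rho$ is orthogonal to every product of between $1$ and $e$ characters $\omega^A$ with $A\in\mathcal S$. Products of one or two of them give all the characters except $\pi_\omega$, and $\pi_\omega$ is a product of three. Hence $e=2$ and $\rho_\omega$ is a multiple of $\pi_\omega$. By \eqref{theta}, the quadratic terms then add up to a multiple of $\Theta(n,n)=0$.

In every case, then, the second sum in \eqref{one} has total degree at most $4$. The seven polynomials $(x+jn)^e$ are linearly independent for $e\geq6$, so $\deg Q_j\leq5$ for all $j$. Thus every relation of order one has degree at most $5$.

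Finally, replace the $13$ variables $t_A$ by $n^{25},n^{25^2},\dots,n^{25^{13}}$. The relation of order two survives. If the new family had a relation of order one and degree at least $6$, differentiation in $x$ would give one of degree exactly $6$. The left side of \eqref{one} would then have degree at most $24$ in $n$ and in each $t_A$, so it would already vanish before the substitution. We have shown that this is impossible.

The $38$ nonzero polynomials of the new family therefore have Weyl complexity at most $5$, by \cite{K}. By Subsection~\ref{ss:conv}, $\Z^{\times6}$ does not control the family, so the Host--Kra factor of step $5$ is not characteristic. \qed

\end{document}
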